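\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\,d}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\allowdisplaybreaks[2]
\title{The best logarithmic Sobolev constant for submanifolds
at fixed negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

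\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in the logarithmic Sobolev inequality with mean-curvature energy for complete $C^{1,1}$ immersed submanifolds of hyperbolic space, for every curvature $-b^2$, every dimension $m\ge2$ and every codimension. It is the constant of a totally geodesic $\HH^m(-b^2)$, and no other submanifold attains it. In an arbitrary Cartan--Hadamard manifold with sectional curvature at most $-b^2$, we prove the same bound up to an error $C_m\min\{1,b^4\}$. The inequality of Chen and Ma is strictly improved for every $b>0$. The gain is asymptotic to $(m-1)b^2$ for small $b$ and to an Airy term of order $b^{2/3}$ for large $b$, and both terms are optimal. Our transport argument also gives the sharp hyperbolic isoperimetric inequality for minimal submanifolds of codimension at most two.

\medskip
\emph{AMS Classification 2020:} Primary 46E35; Secondary 53C42, 49Q22.
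\end{abstract}

\tableofcontents

\section{Introduction}

Brendle \cite{Br22} proved that the Euclidean logarithmic Sobolev constant is valid on closed submanifolds of Euclidean space, in any codimension, once the squared mean curvature is added to the energy. Chen and Ma \cite{CM26} extended this to Cartan--Hadamard ambient manifolds and gained a term proportional to the curvature bound. Their coefficient is the largest one that serves all curvature bounds at once. They leave open the best constant at a prescribed negative curvature, and that question is the subject of this paper.

We keep their setting. Let $m\ge2$ and $k\ge1$, and let $M^{m+k}$ be complete and simply connected with $\Sec_M\le-b^2$. Let $\iota:\Sigma^m\to M$ be a complete $C^{1,1}$ immersion without boundary, with induced measure $d\sigma$ and mean curvature vector $H=\tr II$. A probability density $f$ on $\Sigma$ is \emph{admissible} if $\sqrt f\in W^{1,2}(\Sigma)$ and $|H|^2f$, $f\log f$ are integrable. Put
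$$
\E(f)=\int_\Sigma\left(\frac{|\nabla f|^2}{f}+|H|^2f\right)\dd\sigma,
\qquad
\W(f)=\E(f)-\int_\Sigma f\log f\dd\sigma .
$$
Let $\mu_m(b)$ be the infimum of $\W$ on a totally geodesic $\HH^m(-b^2)$, so that $\mu_m(0)=m+\frac m2\log(4\pi)$. The inequality of \cite[Theorem~1.1]{CM26} is
\begin{equation}\label{eq:CM}
\W(f)\ge\mu_m(0)+(m-1)^2b^2 .
\end{equation}
No lower bound for this class can exceed $\mu_m(b)$.

\paragraph{The hyperbolic constant.}
Balogh and Krist\'aly \cite{BK} treated complete Euclidean submanifolds by optimal transport. On $\HH^m$ itself, Do, Ganguly, Lam and Lu \cite{DGLL1,DGLL2} obtained inequalities with the Euclidean constant and a spectral shift. Cheng \cite{Ch} showed that $\mu_m(b)$ is attained and that
\begin{equation}\label{eq:Cheng}
\mu_m(b)=\mu_m(0)+m(m-1)b^2-\tfrac13m(m-1)b^4+o(b^4)\qquad(b\to0).
\end{equation}
For submanifolds of hyperbolic space, Case and Mengesha \cite{CaMe} proved the sharp $L^2$ Michael--Simon inequality. Impera, Rimoldi and Veronelli \cite{IRV} proved the $L^1$ inequality with the Euclidean constant in codimension at most four. Our first result settles the logarithmic problem in hyperbolic space.

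\begin{theorem}\label{thm:main}
Let $b>0$ and $M=\HH^{m+k}(-b^2)$. Every admissible density satisfies
\begin{equation}\label{eq:main}
\int_\Sigma\left(\frac{|\nabla f|^2}{f}+|H|^2f-f\log f\right)\dd\sigma\ge\mu_m(b).
\end{equation}
The constant is attained for every $k$. If $f>0$ almost everywhere, equality holds if and only if $\iota$ is an isometry onto a totally geodesic $\HH^m(-b^2)$ and $f$ minimizes $\W$ on that space.
\end{theorem}

\paragraph{Variable ambient curvature.}
Our second result has exactly the hypotheses of \eqref{eq:CM}. Let $-\alpha=-2.338\ldots$ be the largest zero of the Airy function, and put
$$
\mathcal A_m(b)=(m-1)^2b^2+\alpha\bigl(2(m-1)b\bigr)^{2/3}-\left(m-\tfrac23\right)\log b .
$$

\begin{theorem}\label{thm:CH}
Suppose $\Sec_M\le-b^2$ with $b>0$, and let $f$ be admissible. There is a constant $C_m$, depending only on $m$, such that the following hold.
\begin{enumerate}
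\item[(i)] For every $b>0$,
$$
\W(f)\ge\mu_m(0)+(m-1)^2b^2+\frac{(m-1)b^2}{1+(m+4)b^2}.
$$
\item[(ii)] For $b\ge1$, we have $\W(f)\ge\mathcal A_m(b)-C_m$ and $|\mu_m(b)-\mathcal A_m(b)|\le C_m$.
\item[(iii)] For every $b>0$, we have $\W(f)\ge\mu_m(b)-C_m\min\{1,b^4\}$.
\end{enumerate}
\end{theorem}

Thus \eqref{eq:CM} is never sharp for $b>0$, and its distance from the best bound tends to infinity with $b$. The optimal coefficient of $b^2$ near $b=0$ is $m(m-1)$. We expect (iii) to hold with no error term. We prove this only in constant curvature, where it is Theorem~\ref{thm:main}; for variable curvature it remains open.

\paragraph{Minimal submanifolds.}
Brendle \cite{Br21} proved the sharp isoperimetric inequality for Euclidean minimal submanifolds of codimension at most two. In hyperbolic space, Choe and Gulliver \cite{CG92} obtained the model comparison for minimal surfaces with radially connected boundary, while \cite{IRV} gives the Euclidean bound. The transport lemma behind Theorem~\ref{thm:main} gives the model comparison in every dimension.

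\begin{theorem}\label{thm:iso}
Let $\Sigma^m$ be a compact smooth manifold with boundary, minimally immersed in $\HH^{m+2}(-1)$. If $B\subset\HH^m(-1)$ is a ball with $|B|=|\Sigma|$, then $|\partial\Sigma|\ge|\partial B|$.
\end{theorem}

\paragraph{Proofs and organization.}
No formula is known for the minimizer on $\HH^m$, so we reach \eqref{eq:main} through an explicit family of inequalities. Euclidean optimal transport in the half-space model gives a sharp inequality with extremals $e^{-s\cosh r}$. Transport from a submanifold to an ambient measure follows Brendle and Eichmair \cite{BE23} and \cite{BK}; the half-space vector field and the estimate on the normal fibers are the new ingredients. We then show that the energy of the model minimizer is a positive superposition of these inequalities. This uses generalized gamma convolutions \cite{Bo92} and a log-concavity argument in the manner of Yamazato \cite{Ya78}. A one-dimensional entropy inequality controls the superposition. Part~(i) of Theorem~\ref{thm:CH} refines the centered second variation of \cite{OAI26,CM26}, and part~(ii) is a comparison with the Airy equation.

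Section~\ref{sec:prelim} fixes the normalization. Sections~\ref{sec:transport} and~\ref{sec:ground} contain the transport inequality and the analysis of the model. Sections~\ref{sec:constant} and~\ref{sec:equality} prove Theorem~\ref{thm:main}. Sections~\ref{sec:CH} and~\ref{sec:iso} prove Theorems~\ref{thm:CH} and~\ref{thm:iso}.

\section{Normalization and weak identities}\label{sec:prelim}

Multiply the metric by $b^2$ and the density by $b^{-m}$. The curvature bound becomes $-1$, and the original value of $\W$ equals $\W_\tau(f)-m\log b$, where
$$
\W_\tau(f)=\tau\E(f)-\int_\Sigma f\log f\dd\sigma,\qquad\tau=b^2 .
$$
We use this normalization from now on and write $\HH^m=\HH^m(-1)$.

Call a nonnegative function \emph{regular} if its square root is Lipschitz with compact support. Every admissible $f$ is an almost-everywhere limit of regular probability densities $f_j$ with $\W_\tau(f_j)\to\W_\tau(f)$. Indeed, intrinsic cutoffs and truncation give bounded compactly supported approximations, as in the proof of \cite[Proposition~3.2]{CM26}, and these can be mollified in charts. It therefore suffices to prove the inequalities for regular densities.

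For a smooth ambient field $Y$ and a compactly supported $\Psi\in W^{1,1}(\Sigma)$,
\begin{equation}\label{eq:div}
\int_\Sigma\Psi\tr_{T\Sigma}\nabla^MY\dd\sigma=-\int_\Sigma\langle\nabla\Psi+\Psi H,Y\rangle\dd\sigma .
\end{equation}
In Section~\ref{sec:CH} only, we use \cite[Proposition~3.2]{CM26}, which is derived there from \cite{OAI26}. It states that admissible densities in nonpositive ambient curvature satisfy
\begin{equation}\label{eq:flat}
\E(f)\ge2\pi em\exp\left(\frac2m\int f\log f\right),
\quad\text{so that}\quad
\W_\tau(f)\ge m+\frac m2\log(4\pi\tau).
\end{equation}

Finally, let $y>0$ solve $y''=Qy$ on a half-line, with $Q$ nondecreasing. If $yy''-y'^2\to0$ at infinity, then $y$ is log-concave, because $(yy''-y'^2)'=Q'y^2$. This applies to $\Ai$ on $(-\alpha,\infty)$ and to $\sqrt s\,K_0(s)$ on $(0,\infty)$, where $K_\nu$ is the modified Bessel function.

\section{Transport in the half-space}\label{sec:transport}

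Let $n=m+k$, and realize $\HH^n$ as $\{y_n>0\}\subset\R^n$ with metric $y_n^{-2}|dy|^2$. Write $e$ for the vertical unit vector and $z=\iota\cdot e$ for the height on $\Sigma$. The subscript $E$ refers to the Euclidean metric, and $\top,\perp$ denote tangential and normal parts. We have
$$
d\sigma=z^{-m}d\sigma_E,\qquad zH_E=h-me^\perp,\qquad z|II_E^\circ|_E=|II^\circ|,
$$
where $h$ is a normal vector of Euclidean length $|H|$, and the circle denotes the trace-free part.

\begin{lemma}\label{lem:transport}
Let $g\ge0$ be bounded with compact support in $\Sigma$. Let $F$ be continuous and positive on a compact set $K\subset\HH^n$ and zero elsewhere, with $\int F\dd y=\int g\dd\sigma$. There are a locally semiconvex function $\psi$ on $\Sigma$ and probability densities $p_x$ on the affine planes $P_x=\nabla_E\psi(x)+(T_x\Sigma)^\perp$ with the following properties. The measure $\pi=p_x(y)\dd y\;g(x)\dd\sigma(x)$ has second marginal $F\dd y$. At $\pi$-almost every $(x,y)$,
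\begin{equation}\label{eq:MA}
A:=\Hess_E\psi-II_E\cdot y>0,\qquad g(x)p_x(y)\le z^mF(y)\det A .
\end{equation}
\end{lemma}
\begin{proof}
Kantorovich duality \cite[Theorem~5.10]{Vi} gives a coupling $\pi$ of $g\dd\sigma$ and $F\dd y$, and a continuous function $\psi^*$ on $K$, such that $\pi$ is carried by the set of pairs $(x,y)$ with
$$
\iota(x)\cdot y-\psi^*(y)=\psi(x):=\max_{y'\in K}\bigl(\iota(x)\cdot y'-\psi^*(y')\bigr).
$$
Let $\Gamma(x)$ be the set of such $y$. Since $\iota$ is $C^{1,1}$, the function $\psi$ is semiconvex in charts. At almost every $x$, both $D\iota$ and the subdifferential of $\psi$ are differentiable \cite[Theorem~14.25]{Vi}. Fix such a point and a chart that is orthonormal there.

If $y\in\Gamma(x')$, then $\psi-\iota\cdot y$ has a minimum at $x'$. Hence $\Gamma(x)\subset P_x$ and $A\ge0$ on $\Gamma(x)$. Moreover, for $|x'-x|\le r$, every $y\in\Gamma(x')$ satisfies
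$$
y^\top=\nabla_E\psi(x)+A(x,y)(x'-x)+o(r).
$$
So each slice of $\Gamma(\overline B_r(x))$ with $y^\perp$ fixed has measure at most $(|\det A|+o(1))|B_r|$. These compact sets decrease to $\Gamma(x)$. For a compact set $Q$ we have
$$
\pi(B_r(x)\times Q)\le\int_{\Gamma(\overline B_r(x))\cap Q}F\dd y .
$$
Divide by $|B_r|$ and let $r\to0$. By Lebesgue differentiation, the conditional measures $\pi_x$ satisfy
$$
gz^{-m}\pi_x(Q)\le\int_{\Gamma(x)\cap Q}F\det A\dd y^\perp
$$
for almost every $x$, simultaneously for all finite unions $Q$ of closed rational cubes. This extends to all Borel sets and proves \eqref{eq:MA}.
\end{proof}

The singular part of the Laplacian of $\psi$ is nonnegative. Consequently, for $\chi\ge0$ Lipschitz with compact support, the pointwise divergence of $\chi\nabla_E\psi$ has nonpositive integral.

\begin{lemma}\label{lem:fiber}
Let $P$ be an affine $k$-plane, let $e^\perp$ be the projection of $e$ onto its direction, and put $\epsilon=|e^\perp|$. For every bounded probability density $p$ with compact support in $P\cap\HH^n$ and every $y_0\in\R^n$,
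$$
\int_P\left[y_n\log\bigl((2\pi y_n)^{k/2}p\bigr)+\tfrac12|y-y_0|^2\right]p\dd y\ge-\tfrac12\epsilon^2 .
$$
\end{lemma}
\begin{proof}
The left side is smallest when $y_0$ is the barycenter of $p$, whose height we call $\bar z$. Put $\lambda=\min\{1,\bar z/\epsilon^2\}$. The point $y_1=y_0-\lambda e^\perp$ has height $c=\bar z-\lambda\epsilon^2\ge0$. Let $p_1=(2\pi y_n)^{-k/2}e^{-|y-y_1|^2/(2y_n)}$ on $P\cap\HH^n$. If $\epsilon>0$, integration over the $k-1$ horizontal directions gives
$$
\int y_np_1\dd y=\int_0^\infty\sqrt{\frac{\xi}{2\pi\epsilon^2}}\,e^{-(\xi-c)^2/(2\epsilon^2\xi)}\dd\xi=c+\epsilon^2=\frac{\bar z}\lambda .
$$
The middle equality is the elementary formula for $K_{3/2}$, and the result also holds for $\epsilon=0$. The left side of the lemma equals $\int y_np\log(p/p_1)-\lambda^2\epsilon^2/2$. By Jensen's inequality it is at least
$$
\bar z\log\lambda-\tfrac12\lambda^2\epsilon^2=\epsilon^2\bigl(\lambda\log\lambda-\tfrac12\lambda^2\bigr).
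$$
Now use $2\log\lambda\ge\lambda-1/\lambda$ for $0<\lambda\le1$.
\end{proof}

For $s>0$, $j\in\mathbb Z$ and $\nu=(m-1)/2$, define
$$
Z_j(s)=(2\pi)^\nu\int_0^\infty\xi^{j-\nu-1}e^{-(\xi+s^2/\xi)/2}\dd\xi=2(2\pi)^\nu s^{j-\nu}K_{\nu-j}(s).
$$
In $\HH^m$ we have $s\cosh d(y,se)=(|y|^2+s^2)/(2y_m)$. Therefore $Z_0(s)=\int_{\HH^m}e^{-s\cosh r}$, where $r$ is the distance from a point.

\begin{proposition}\label{prop:exp}
Let $M=\HH^n$, and let $g=e^{-\varphi}$ be regular with $\int_\Sigma g\dd\sigma=Z_0(s)$. Then
\begin{equation}\label{eq:exp}
\int_\Sigma\bigl[|\nabla\varphi|^2+|H|^2+(\varphi-m+1)^2\bigr]g\dd\sigma\ge(s^2+m^2-1)Z_0(s)+2Z_1(s).
\end{equation}
Suppose also that $\varepsilon\le s\le1/\varepsilon$, that $|II^\circ|\ge\varepsilon$ on a compact set $X\subset\Sigma$, and that $\int_Xg\dd\sigma\ge\varepsilon$. Then the two sides differ by at least a positive constant depending only on $\iota$, $X$ and $\varepsilon$.
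\end{proposition}
\begin{proof}
The function
$$
F_s(y)=y_n^{-m}(2\pi y_n)^{-k/2}\exp\left(-\frac{|y|^2+s^2}{2y_n}\right)
$$
satisfies $\int F_s=Z_0$ and $\int y_nF_s=Z_1$. Apply Lemma~\ref{lem:transport} with $F=c_KF_s\mathbf 1_K$, where $K$ exhausts $\HH^n$ and $c_K\downarrow1$ normalizes the mass. Define $D$ on $\{g>0\}$ by
$$
gD=z^m\operatorname{div}_E\Bigl[z^{1-m}g\bigl(\nabla_E\psi-(\varphi+1)e^\top\bigr)\Bigr],
\qquad\text{so that}\qquad\int gD\dd\sigma\le0 .
$$
Put $\xi=z\nabla_E\varphi$, whose Euclidean length is $|\nabla\varphi|$. Also put $\epsilon=|e^\perp|$ and $a=\xi-h+e^\perp$. For $y\in P_x$ we have $\Delta_E\psi=\tr A+H_E\cdot y$, and hence
\begin{align*}
D&=z\tr A+\bigl(h-me^\perp-(m-1)e^\top\bigr)\cdot\bigl(y-(\varphi+1)e\bigr)-\xi\cdot(y-\varphi e)\\
&=z\tr A-a\cdot(y-\varphi e)-h\cdot e+\epsilon^2-(m-1)(y_n-\varphi-1).
\end{align*}
Note that $|a|^2=|\nabla\varphi|^2+|H|^2-2h\cdot e+\epsilon^2$. With $y_0=\varphi e+a$, completing the square gives
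\begin{align*}
R&:=D+\tfrac12\bigl(|\nabla\varphi|^2+|H|^2+\varphi^2-s^2\bigr)-(m-1)(\varphi+1)\\
&\phantom{:}=z\tr A-(m-1)y_n+\varphi y_n-\tfrac12(|y|^2+s^2)+\tfrac12|y-y_0|^2+\tfrac12\epsilon^2 .
\end{align*}
The function $R$ depends only on $x$. Let $B=zA/y_n$ and $\mathcal D=\tr B-m-\log\det B\ge0$. Inequality \eqref{eq:MA} says that
$$
(2\pi y_n)^{k/2}p_x\le c_K\det B\,\exp\left(\varphi-\frac{|y|^2+s^2}{2y_n}\right).
$$
Taking logarithms and multiplying by $y_n$, we obtain
$$
R\ge y_n(1-\log c_K+\mathcal D)+y_n\log\bigl((2\pi y_n)^{k/2}p_x\bigr)+\tfrac12|y-y_0|^2+\tfrac12\epsilon^2 .
$$
Integrate against $p_x$, use Lemma~\ref{lem:fiber}, and then integrate against $g\dd\sigma$:
$$
\int Rg\dd\sigma\ge(1-\log c_K)c_K\int_Ky_nF_s\dd y+\int y_n\mathcal D\dd\pi .
$$
The first term on the right tends to $Z_1$. This proves \eqref{eq:exp}.

For the last assertion, choose a compact set $K_0\subset\HH^n$, depending only on $\varepsilon$, such that $\pi(X\times K_0)\ge\varepsilon/2$ for large $K$. If $\mathcal D\le\eta\le1$, then $|B-I|\le C\sqrt\eta$. Along $P_x$, the trace-free part of $A$ is affine with linear part $-II_E^\circ$. Thus, for $x\in X$, the set $\{y\in P_x\cap K_0:\mathcal D\le\eta\}$ lies in a slab of width $C\sqrt\eta$, and $F\det A\le C$ on this set. By \eqref{eq:MA}, the part of $X\times K_0$ where $\mathcal D\le\eta$ has $\pi$-measure at most $C\sqrt\eta$. For a small fixed $\eta$, the remaining part gives a uniform positive lower bound for $\int y_n\mathcal D\dd\pi$.
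\end{proof}

From now on a dot over a function of $s$ denotes $s\,d/ds$. Put
$$
q=Z_1/Z_0,\qquad\theta=\dot q/q,\qquad\delta=2-\theta .
$$
We have $\dot Z_j=-s^2Z_{j-1}$, and integration by parts gives $Z_{j+1}-s^2Z_{j-1}=(2j+1-m)Z_j$. It follows that
\begin{equation}\label{eq:Bessel}
\begin{gathered}
\dot Z_0/Z_0=-(q+m-1),\qquad\dot q=q(q+m-1)-s^2,\\
Z_2/Z_1=q+\delta,\qquad\dot\delta=\delta(2q+\delta+m-3)-2q .
\end{gathered}
\end{equation}
The density $e^{-s\cosh r}/Z_0$ on $\HH^m$ has entropy $S_0=\log Z_0+q+m-1$. The variance of $s\cosh r$ for this density is $v_0=q+m-1-\dot q>0$, and $\dot S_0=-v_0$. The function $S_0$ maps $(0,\infty)$ onto $\R$, since $Z_0\to\infty$ as $s\to0$ and the density concentrates at a point as $s\to\infty$.

\begin{lemma}\label{lem:Bessel}
For $m\ge2$ we have $0<\delta\le1$ and $m\theta\ge2v_0$. For $m\ge4$ we also have $\dot\delta\ge\delta(1-\delta)$ and $s-q\ge\delta$.
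\end{lemma}
\begin{proof}
Cauchy--Schwarz gives $Z_0Z_2>Z_1^2$, so $\delta>0$. Put
$$
y_1=1-\delta,\qquad y_2=m\theta-2v_0=2q+2-\delta(m+2q),\qquad y_3=\dot\delta-\delta(1-\delta).
$$
Differentiation using \eqref{eq:Bessel} and $\dot q=q(2-\delta)$ gives
\begin{align*}
\dot y_1&=(2q+\delta+m-2)y_1-(m-2),\\
\dot y_2&=(2q+m)y_2-m(1-\delta)(2-\delta),\\
\dot y_3&=(2q+2\delta+m-2)y_3-(m-4)\delta(1-\delta).
\end{align*}
These functions grow at most polynomially, and $q\sim s$ at infinity. A negative value of $y_1$ would force exponential growth, so $y_1\ge0$. The same argument then applies to $y_2$, and to $y_3$ when $m\ge4$. Finally, $q+\delta=sK_{\nu-2}/K_{\nu-1}\le s$ when $|\nu-2|\le\nu-1$, that is, when $m\ge4$.
\end{proof}

\begin{corollary}\label{cor:entropy}
Let $M=\HH^n$, and let $\rho$ be a regular probability density with entropy $S=-\int\rho\log\rho$. For every $s>0$,
$$
\E(\rho)+\Var_\rho(\log\rho)\ge s^2+m^2-1+2q-q^2+mq\bigl(e^{-2(S-S_0(s))/m}-1\bigr).
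$$
\end{corollary}
\begin{proof}
Define $\Phi$ by $\Phi(S_0(s))=s^2+m^2-1+2q-q^2$. Choose $s'$ with $S_0(s')=S$, and apply Proposition~\ref{prop:exp} to $g=Z_0(s')\rho$. The mean of $\varphi-m+1$ is $q(s')$, so the left side above is at least $\Phi(S)$. By \eqref{eq:Bessel}, $\Phi'(S_0)=-2q$. By Lemma~\ref{lem:Bessel}, $d\log q/dS_0=-\theta/v_0\le-2/m$. Integrating from $S_0(s)$ to $S$ proves the claim.
\end{proof}

\section{The model ground state}\label{sec:ground}

A radial function on $\HH^d$ is regarded as a function of $t=\cosh r$, so that $\Delta y=(t^2-1)y''+d\,ty'$. Let $\mathcal P$ be the cone of Stieltjes functions
$$
p(t)=a+\int_{[1,\infty)}\frac{\rho(dc)}{t+c},\qquad t>-1,\quad a\ge0,\quad\rho\ge0 .
$$
Equivalently, $p\ge0$ on $(-1,\infty)$, and $p$ extends holomorphically to $\mathbb C\setminus(-\infty,-1]$ with $\im p\le0$ on the upper half-plane. A sequence in $\mathcal P$ that is bounded at one point has a subsequence converging locally uniformly to a member of $\mathcal P$. See \cite[Chapters~2 and~7]{SSV} for both facts. Let $\mathcal T_d$ be the set of positive functions $y$ on $(-1,\infty)$ with
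$$
-\frac{y'}y-\frac{d-2}{2(1+t)}\in\mathcal P .
$$

\begin{lemma}\label{lem:ground}
Let $d\ge2$, $V'\in\mathcal P$ and $V(\infty)=\infty$. The positive ground state of $-\Delta+V(\cosh r)$ on $\HH^d$ belongs to $\mathcal T_d$.
\end{lemma}
\begin{proof}
We first treat the bounded potentials
\begin{equation}\label{eq:V}
V(t)=-\frac A{1+t}-\int\frac{\eta(c)}{t+c}\dd c,\qquad A>0,\quad0\le\eta\in C_c^\infty(1,\infty),\quad\eta\not\equiv0,
\end{equation}
assuming that the bottom $\lambda$ of the spectrum is negative. The ground state solves
$$
(t^2-1)y''+d\,ty'=(V-\lambda)y
$$
and is analytic at $t=1$. It continues to the upper half-plane and is $C^1$ up to $\R\setminus\{-1\}$. The points $\infty$ and $-1$ are regular singular points. At $\infty$ we normalize $y=t^{-\beta}(1+O(1/t))$, where $\beta>d-1$ and $\beta(\beta-d+1)=-\lambda$. At $-1$ the exponents are $-\gamma$ and a positive number, where $\gamma>(d-2)/2$ and $\gamma(2\gamma-d+2)=A$. Thus $\tilde y=(1+t)^\gamma y$ satisfies $\tilde y'=O(|1+t|^{\varepsilon-1})$ near $-1$, with some $\varepsilon>0$ and locally uniformly in the parameters.

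We claim that $\tilde y$ has no real zero. It is positive on $[1,\infty)$. On $(-1,1]$ we have $V\le V(1)<\lambda$, and the equation shows that $y$ increases as $t$ decreases from $1$. On $(-\infty,-1)$ put $J=(t^2-1)^{d/2}y'\bar y$. Then $J(-\infty)=0$ and
$$
J'=(t^2-1)^{d/2}|y'|^2+(t^2-1)^{d/2-1}(V-\lambda)|y|^2,\qquad\im V(t)=\pi\eta(-t)\ge0 .
$$
Let $c_1$ be the maximum of the support of $\eta$. For $t\le-c_1$ we have $V-\lambda>0$, so $J>0$. For $-c_1<t<-1$ we have $\im J>0$. Hence $y\ne0$ and $\im(y'/y)\ge0$ on $(-\infty,-1)$. Finally, the local solution at $-1$ with positive exponent has constant argument for $t<-1$, and so has $\im J=0$. Therefore $y$ is not that solution, and $\tilde y(-1)\ne0$.

Now increase $A$ until $\gamma>d-1$, and then scale $\eta$ to zero. The eigenvalue stays negative along this path, and at its end $y=(1+t)^{-\gamma}$. The function $(t+i)^{\beta-\gamma}\tilde y$ is jointly continuous in the parameters and in $t$ on the closed half-plane, including $\infty$. It never vanishes on the boundary. By the argument principle, it never vanishes inside.

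The harmonic function $\im(\tilde y'/\tilde y)$ is nonnegative on $\R\setminus\{-1\}$, tends to zero at $\infty$, and is $o(|1+t|^{-1})$ at $-1$. By the Phragm\'en--Lindel\"of principle it is nonnegative. So $-\tilde y'/\tilde y$ decreases to zero on $(-1,\infty)$ and belongs to $\mathcal P$. Thus $y\in\mathcal T_d$.

A general potential has $V'=a+\int_1^\infty\rho([1,c])(t+c)^{-2}\dd c$. It is therefore a locally uniform limit on $[1,\infty)$ of increasing functions $V_j$ which have the form \eqref{eq:V} up to additive constants. The bottoms $\lambda_j$ of their spectra are bounded, and $V_j(\infty)\to\infty$. Hence the first part applies for large $j$. The normalized ground states are bounded in $W^{1,2}$ and tight in $L^2$. They converge to the ground state for $V$, and by the equation they converge in $C^1_{\rm loc}(1,\infty)$. The compactness property of $\mathcal P$ completes the proof.
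\end{proof}

\begin{proposition}\label{prop:U}
For every $\tau>0$ there is a decreasing log-convex bijection $U:(-1,\infty)\to(0,\infty)$ with
\begin{equation}\label{eq:ODE}
4\tau\bigl[(t^2-1)U''+mtU'\bigr]+U\log U^2=0 .
\end{equation}
The functions $U$, $U'$, $U''$ decay faster than every power of $t$, while $U'/U$ and $U''/U'$ tend to zero at infinity. Moreover,
\begin{equation}\label{eq:mixture}
4U'(t)^2=\int_0^\infty s^2e^{-st}\omega(s)\frac{ds}s,\qquad\omega(s)=s^{m-2}e^{-s}\Pi(s),
\end{equation}
where $\Pi$ is positive and nondecreasing, and $\log\Pi$ is a concave function of $\log s$.
\end{proposition}
\begin{proof}
Minimize $\W_\tau(y^2)$ on $\HH^m$ over those $y\in\mathcal T_2$ for which $y^2$ is admissible. This class contains a multiple of $e^{-t}$. By the Sobolev and Jensen inequalities, a minimizing sequence has bounded energy and bounded $\int y^2|\log y^2|$. Radial monotonicity gives $y^2\le1/|B_r|$ at distance $r$, so the sequence is tight in $L^2$. A subsequence converges weakly in $W^{1,2}$, strongly in $L^2$ and in some $L^{2+\varepsilon}$, and pointwise for $t>1$. By log-convexity, $-y'/y$ stays bounded at any $t>1$ where the limit is positive. Hence the limit $y$ belongs to $\mathcal T_2$, and it is a minimizer by Fatou's lemma.

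Let $y_1$ be the normalized ground state for $V=-(\log y^2)/(4\tau)$. Lemma~\ref{lem:ground} gives $y_1\in\mathcal T_m\subset\mathcal T_2$, and
$$
\W_\tau(y_1^2)\le4\tau\int\bigl(|\nabla y_1|^2+Vy_1^2\bigr)\le4\tau\int\bigl(|\nabla y|^2+Vy^2\bigr)=\W_\tau(y^2).
$$
The first inequality is the positivity of relative entropy, and it is strict unless $y_1=y$. So $y_1=y$. A multiple $U$ of $y$ therefore solves \eqref{eq:ODE}, on all of $(-1,\infty)$ by analyticity.

The function $p=-U'/U\in\mathcal P$ satisfies $0\le-p'\le p/(1+t)$ and
$$
(t^2-1)(p^2-p')-mtp=-(\log U^2)/(4\tau).
$$
The right side tends to infinity and is $O(t)$. Thus $tp\to\infty$ and $p\to0$, which gives the assertions at infinity.

Differentiating \eqref{eq:ODE} shows that $v=-U'$ satisfies
$$
(t^2-1)v''+(m+2)tv'=(V+\text{const})\,v .
$$
It is a positive, rapidly decaying eigenfunction on $\HH^{m+2}$, and hence the ground state. Applying Lemma~\ref{lem:ground} with $d=m+2$, we find that $w=4v^2$ satisfies
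$$
-\frac{w'}w=\frac m{1+t}+\int_{[1,\infty)}\frac{\rho(dc)}{t+c}.
$$
In particular $v\ge c(1+t)^{-m/2}$ near $-1$, so $U(-1+)=\infty$.

To prove \eqref{eq:mixture}, consider first a function $w$ with this logarithmic derivative and $\rho=\sum a_j\delta_{c_j}\ne0$, a finite sum with $c_j>1$. Then $w=\int_0^\infty e^{-s(1+t)}\phi(s)\dd s$, where $\phi$ is a convolution of $s^{m-1}$ with gamma densities. Hence $\Pi=\phi/s^{m-1}$ is nondecreasing. With $\kappa(\xi)=\sum a_je^{-(c_j-1)\xi}$, the formula for $w'/w$ becomes $s\phi=\phi*(m+\kappa)$. Differentiating gives
$$
\frac{\dot\Pi}\Pi(s)=\kappa(0)-\int_0^s|\kappa'(\xi)|\frac{\phi(s-\xi)}{\phi(s)}\dd\xi .
$$
The left side has negative derivative near $0$, by the power series of $\phi$. Suppose its derivative first vanishes at $s_1$. Then $\phi'/\phi=(m-1+\dot\Pi/\Pi)/s$ is strictly decreasing on $(0,s_1]$. So $\phi(s-\xi)/\phi(s)$ has positive derivative at $s_1$ for $0<\xi<s_1$, and the displayed formula gives a contradiction. Thus $\dot\Pi/\Pi$ decreases.

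In general, approximate $\rho$ by finite sums. The continuity theorem for Laplace transforms and the monotonicity of the approximating functions give \eqref{eq:mixture} with the same two properties of $\Pi$. Finally, $\Pi>0$ because $w'/w\to0$.
\end{proof}

The function $\Pi$ grows at most polynomially, by concavity. It vanishes to infinite order at $0$, because $U'(1/s)^2\ge c\,s^m\Pi(s)$ for small $s$.

\section{The hyperbolic constant}\label{sec:constant}

Let $M=\HH^n$, and fix $U$ from Proposition~\ref{prop:U}. For a regular function $u^2\not\equiv0$ on $\Sigma$, define $t$ by $u=U(t)$, with $t=\infty$ where $u=0$. Then $\inf t>-1$. Every $e^{-st}$ is regular, since $U''/U'\to0$. Put
\begin{align*}
\F(u)&=\int_\Sigma\Bigl[4|\nabla u|^2+|H|^2u^2+\tau^{-1}\bigl(u^2-u^2\log u^2\bigr)\Bigr]\dd\sigma,\\
\F_s&=\int_\Sigma\bigl[s^2|\nabla t|^2+|H|^2+s^2(t^2-1)-2(m-1)(st+1)\bigr]e^{-st}\dd\sigma .
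\end{align*}
Let $G(t)=\int e^{-st}\omega\dd s/s$. Then $G''=4U'^2\le(U^2)''$ by log-convexity. The inequality is strict, since $U'/U$ is a nonconstant member of $-\mathcal P$. Hence $G<U^2$. By \eqref{eq:ODE}, the two sides of
$$
(t^2-1)G''+2(m-1)(tG'-G)=\tau^{-1}\bigl(U^2-U^2\log U^2\bigr)
$$
have the same derivative, and both vanish at infinity. Therefore
\begin{equation}\label{eq:split}
\F(u)=\int_0^\infty\F_s\,\omega(s)\frac{ds}s+\int_\Sigma|H|^2\bigl(U^2-G\bigr)(t)\dd\sigma .
\end{equation}

On the model $\HH^m$ with $t=\cosh r$, the identity $\int\Delta e^{-st}=0$ and \eqref{eq:Bessel} give $\F_s=2Z_1$. Define the measure $d\mm=Z_1\omega\dd s/s$. Using also \eqref{eq:ODE}, we get
\begin{equation}\label{eq:model}
\F(U)=2\int d\mm=\tau^{-1}N,\qquad N:=\int_{\HH^m}U^2,\qquad\W_\tau(U^2/N)=\log N .
\end{equation}

Return to $\Sigma$, and put $Z(s)=\int e^{-st}\dd\sigma$, $\zeta=Z/Z_0$ and $a=\log\zeta$. For the probability density $\rho_s=e^{-st}/Z$, the mean of $st$ is $q+m-1-\dot a$ and the entropy is $S_0+a-\dot a$. Hence Corollary~\ref{cor:entropy} gives
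\begin{align*}
\F_s/Z&=\E(\rho_s)+\Var_{\rho_s}(\log\rho_s)+(q-\dot a)^2-s^2-m^2+1\\
&\ge2q-2q\dot a+\dot a^2+mq\bigl(e^{-2(a-\dot a)/m}-1\bigr).
\end{align*}
Together with \eqref{eq:split} and \eqref{eq:model}, this yields $\F(u)-\F(U)\ge2\mathcal I$, where
$$
\mathcal I=\int\left\{\zeta\left[\frac{\dot a^2}{2q}-\dot a+\frac m2\bigl(e^{-2(a-\dot a)/m}-1\bigr)\right]+\zeta-1\right\}d\mm .
$$
The densities of $\mm$ and $\zeta\mm$ decay exponentially at infinity and vanish to infinite order at zero. The functions $a$, $\dot a$ and $1/q$ are bounded by powers of $s+1/s$. So $\mathcal I$ is well defined.

\begin{lemma}\label{lem:oned}
Let $\chi(s)=1$ if $m\ge4$, and $\chi(s)=s$ if $m=2,3$. If $\int\zeta\chi\dd\mm=\int\chi\dd\mm$, then $\mathcal I\ge0$.
\end{lemma}
\begin{proof}
Suppose $m\ge4$. Since $e^x-1\ge x$,
$$
\mathcal I\ge\int\left(\frac{\dot a^2}{2q}-a\right)\zeta\dd\mm .
$$
Introduce the coordinate $\ell$ with $d\ell=\sqrt q\dd s/s$. Then $d\mm=e^{-W}d\ell$ with $W=-\log(\omega Z_0\sqrt q)$, and
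$$
\dot W=s+q+\delta/2-\dot\Pi/\Pi .
$$
The function $\dot\Pi/\Pi$ is nonnegative and nonincreasing. By Lemma~\ref{lem:Bessel}, in the sense of distributions,
$$
qW_{\ell\ell}=\ddot W-\frac\theta2\dot W\ge q+\frac12\Bigl[\delta\Bigl(s-q-1+\frac\delta2\Bigr)+\dot\delta\Bigr]\ge q+\frac{\delta^2}4 .
$$
Thus $W-\ell^2/2$ is convex on an interval. The Bakry--\'Emery criterion \cite[Section~5.7]{BGL} then gives $\int\zeta\log\zeta\dd\mm\le\frac12\int\zeta a_\ell^2\dd\mm$ whenever $\zeta$ has mean one. This is the claim.

Suppose $m=2,3$, and put $h=Z_1\omega$. The function
$$
s^{1-m/2}h(s)=c\,e^{-s}\,\Pi(s)\sqrt s\,K_{\nu-1}(s)
$$
is log-concave in $s$. Indeed, $\Pi'/\Pi$ is nonincreasing, $\sqrt s\,K_{-1/2}$ is a multiple of $e^{-s}$, and $\sqrt s\,K_0$ was treated in Section~\ref{sec:prelim}. By the normalization there is an increasing bijection $T$ of $(0,\infty)$ with $\zeta(s)h(s)=h(T)T'$. Put $\kappa=s/T$. We discard $\dot a^2$ and use
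\begin{gather*}
\tfrac m2\bigl(e^{-2y/m}-1\bigr)\ge\tfrac m2(\kappa-1-\kappa\log\kappa)-\kappa y,\qquad y=a-\dot a,\\
(\kappa-1)\dot a\,\zeta h=s\bigl((\kappa-1)\zeta h\bigr)'+\zeta h\bigl[\kappa^2T'-\kappa-(\kappa-1)\dot h/h\bigr],\\
a=\log T'+\log\bigl(h(T)/h(s)\bigr),\qquad\kappa T'-\log T'\ge1+\log\kappa .
\end{gather*}
The integrand of $\mathcal I$ with respect to $ds/s$ is then at least
$$
s\bigl((\kappa-1)\zeta h\bigr)'-h+\kappa\zeta h\left\{1+(T-s)\frac{h'(s)}{h(s)}-\log\frac{h(T)}{h(s)}-\Bigl(\frac m2-1\Bigr)\Bigl(\frac Ts-1-\log\frac Ts\Bigr)\right\}.
$$
The expression in braces is at least one, by the log-concavity above. Moreover,
$$
\int\kappa\zeta h\frac{ds}s=\int h(T)\frac{dT}T=\int d\mm<\infty .
$$
Hence $\kappa\zeta h\to0$ along a sequence tending to each endpoint, and $\zeta h\to0$ there as well. Integration between these sequences gives $\mathcal I\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: the inequality]
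Let $f$ be a regular probability density, and take $u^2=cf$ with $c>0$. Then $\int\zeta\chi\dd\mm=\int_\Sigma\Theta(t)\dd\sigma$, where
$$
\Theta(t)=\int_0^\infty e^{-st}q\chi\omega\frac{ds}s
$$
decreases continuously from $\infty$ to $0$ on $(-1,\infty)$. So some $c$ gives the normalization of Lemma~\ref{lem:oned}. For this value,
\begin{equation}\label{eq:chain}
N=\tau\F(U)\le\tau\F(u)=c\bigl(\W_\tau(f)+1-\log c\bigr)\le e^{\W_\tau(f)} .
\end{equation}
Thus $\W_\tau(f)\ge\log N$ on every $\Sigma$. By \eqref{eq:model}, equality holds for $U^2/N$ on a totally geodesic $\HH^m$. Therefore $\mu_m(b)=\log N-m\log b$, and \eqref{eq:main} follows.
\end{proof}

\section{Equality in the hyperbolic inequality}\label{sec:equality}

\begin{proof}[Proof of Theorem~\ref{thm:main}: equality]
Suppose $f>0$ almost everywhere and $\W_\tau(f)=\log N$. Apply the preceding proof to the approximations $f_j$ of Section~\ref{sec:prelim}. Both inequalities in \eqref{eq:chain} become equalities in the limit. The second one forces $c_j\to N$, so $t_j$ converges almost everywhere to a finite limit. The first one forces the last term of \eqref{eq:split} to tend to zero. Fatou's lemma gives $H=0$.

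Suppose that $|II^\circ|$ is bounded below by a positive constant on a compact set $X$ of positive measure. For $1\le s\le2$ and $t>-1$ we have $(1+|t|)e^{-st}\le CU(t)^2$, since $U'/U\to0$. By Fatou's lemma, $\int_Xe^{-2t_j}\dd\sigma$ is bounded below. Hence, uniformly for $s\in[1,2]$ and large $j$, the densities $\rho_{s,j}$ have bounded entropy and give a definite mass to $X$, and $Z$ is bounded below. The parameter $s'$ in the proof of Corollary~\ref{cor:entropy} stays in a compact interval. By the last assertion of Proposition~\ref{prop:exp}, the lower bound for $\F_s$ improves by a fixed amount for all these $s$. Since $\omega>0$, this contradicts $\F(u_j)\to\F(U)$.

Therefore $II=0$ almost everywhere. In the hyperboloid model, the linear span of the position vector and the tangent space is then locally constant. Each component of $\Sigma$ is mapped by a local isometry into a totally geodesic $\HH^m$. By completeness this map is a covering, and so an isometry. If the components have masses $p_i$, then $\W_\tau(f)\ge\log N-\sum p_i\log p_i$. Hence there is only one component. The converse is the definition of $\mu_m(b)$.
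\end{proof}

\section{Variable ambient curvature}\label{sec:CH}

In this section $\Sec_M\le-1$. For the distance $r$ from a point of $M$, put $\epsilon^2=1-|\nabla_\Sigma r|^2$.

\subsection{The explicit correction}

We use a multiple of the radial field in \cite[Section~5]{CM26}. Put
$$
\gamma(r)=\frac{m-1}{\sinh^{m-1}r}\int_0^r\sinh^{m-1}\xi\dd\xi,\qquad\delta=\gamma\coth r-\gamma' .
$$
It solves $\gamma'+(m-1)\gamma\coth r=m-1$. Comparison with a subsolution and a supersolution gives
$$
\frac{(m-1)\sinh r}{(m-1)\cosh r+1}\le\gamma<\tanh r,
\quad\text{and hence}\quad
0<\gamma'\le\frac\gamma{\sinh r}\le\sqrt{1-\gamma^2}.
$$
In particular $0\le\delta<1$. Also $\delta\le\gamma^2$, because
$$
(\gamma^2-\delta)'+m\coth r\,(\gamma^2-\delta)=\frac{m-2}m\,\gamma(1-\delta)\ge0 .
$$

\begin{proof}[Proof of Theorem~\ref{thm:CH}(i)]
Fix a relatively compact smooth domain $\Omega\subset\Sigma$. Let $\mu_\Omega(\tau)$ be the infimum of $\W_\tau(u^2)$ over normalized $u\in W_0^{1,2}(\Omega)$. By \eqref{eq:flat} and Rellich's theorem, it is attained at some $f=u^2$. The function $\mu_\Omega$ is concave, and $\mu_\Omega'(\tau)=\E(f)$ wherever it is differentiable. Write $\langle\cdot\rangle$ for means with respect to $f$. The second variation along $f(1+x\eta)$, with $\eta$ Lipschitz and $\langle\eta\rangle=0$, gives
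\begin{equation}\label{eq:Poincare}
\Var_f(\eta)\le2\tau\langle|\nabla\eta|^2\rangle .
\end{equation}

Choose the center $p$ of $r$ to minimize $\langle\int_0^r\gamma\rangle$. The map $\gamma(r)\log_p/r$ then has mean zero. Put $G=\langle\gamma^2\rangle$. Summing \eqref{eq:Poincare} over the coordinates of this map and using Rauch comparison, we get
$$
G\le2\tau\langle Q\rangle,\qquad Q=(1-\epsilon^2)\gamma'^2+(m-1+\epsilon^2)\frac{\gamma^2}{\sinh^2r}\le m(1-\gamma^2).
$$
Hessian comparison gives $\tr_{T\Sigma}\nabla^M(\gamma\nabla^Mr)\ge m-1+\delta\epsilon^2$. By \eqref{eq:div} and Cauchy--Schwarz,
$$
\E(f)\,G\ge(m-1)^2+2(m-1)\langle\delta\epsilon^2\rangle .
$$
Substituting $m\gamma\coth r=m-1+\delta$ and $m\gamma'=(m-1)(1-\delta)$ yields
$$
mQ=(m-1)^2+2(m-1)\delta\epsilon^2+(m-1)\delta^2-m(m-1)\gamma^2-\epsilon^2\bigl((m-2)\delta^2+m\gamma^2\bigr).
$$
These three relations and $\delta\le\gamma^2$ imply
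$$
\left(\E(f)-\frac m{2\tau}-(m-1)^2\right)G\ge(m-1)\langle\gamma^2(1-\gamma^2)\rangle .
$$
Next apply \eqref{eq:Poincare} to $\gamma^2$:
$$
G(1-G)-\langle\gamma^2(1-\gamma^2)\rangle=\Var_f(\gamma^2)\le8\tau\langle\gamma^2(1-\gamma^2)\rangle .
$$
Also $G\le2m\tau(1-G)$, so $1-G\ge(1+2m\tau)^{-1}$. Since $(1+8\tau)(1+2m\tau)\le(1+(m+4)\tau)^2$, we conclude that
$$
\mu_\Omega'(\tau)\ge\frac m{2\tau}+(m-1)^2+\frac{m-1}{(1+(m+4)\tau)^2}
$$
almost everywhere. Integrate from $\tau_0$ to $\tau$, bound $\mu_\Omega(\tau_0)$ below by \eqref{eq:flat}, and let $\tau_0\to0$. Every regular density is supported in some $\Omega$, so (i) follows.
\end{proof}

\subsection{The Airy correction}

Constants in this subsection depend only on $m$, and $\tau$ is large in terms of $m$. Put
$$
\kappa=m-1,\qquad L=(4\tau/\kappa)^{1/3},\qquad\lambda=\tau\kappa^2+\alpha\kappa L .
$$
Part~(ii) concerns the number $\lambda+\frac13\log\tau=\mathcal A_m(b)+m\log b$. Define
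$$
w(r)=\frac{L\Ai(r/L-\alpha)}{\Ai'(-\alpha)},\qquad P=e^{-\kappa r/2}w,\qquad\beta=-\frac{2P'}P,\qquad z=\frac8{P^2}\int_r^\infty P'^2 .
$$
Then $0<w\le C\min\{r,L\}$ and $|w'|\le C$ for $r>0$. Also $w\to r$ in $C^1_{\rm loc}$ as $\tau\to\infty$, and
\begin{equation}\label{eq:Airy}
4\tau(P''+\kappa P')=(\kappa r-\lambda)P .
\end{equation}
Log-concavity and the asymptotics of $\Ai$ give $0\le\beta'\le C(r^{-2}+L^{-2})$. Integration by parts gives $z-2\beta=2P^{-2}\int_r^\infty\beta'P^2$.

Fix a small number $\varepsilon>0$ such that
\begin{equation}\label{eq:surplus}
(\kappa+\epsilon^2)x-\frac{\epsilon^2x^2}{4(1-\varepsilon)}\ge\kappa^2+\frac12
\qquad\text{for }0\le\epsilon\le1,\quad|x-2\kappa|\le10\kappa\varepsilon .
\end{equation}
Then fix $r_0$ so large that, for large $\tau$,
$$
|z(r_0)-2\kappa|\le2\kappa\varepsilon,\qquad\beta\ge\kappa/2\quad\text{and}\quad z\le2\beta+2\quad\text{on }[r_0,\infty).
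$$
Multiplying \eqref{eq:Airy} by $2P'$ and integrating gives, for $r\ge r_0$,
\begin{equation}\label{eq:energy}
\tau(\kappa z-\beta^2)=\lambda-\kappa r-\kappa P^{-2}\int_r^\infty P^2\ge\lambda-\kappa r-2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:CH}(ii) and (iii)]
Let $f=u^2$ be a regular probability density, and let $V_0>0$ be a small constant fixed below. Let $c$ be the least number $c\ge1/\tau$ for which
$$
v=\bigl(u-(1+\varepsilon)\sqrt c\bigr)_+\qquad\text{satisfies}\qquad|\{v>0\}|\le V_0 .
$$
Put $M_c=\int_{\{f>c\}}f$. By minimality, either $c=1/\tau$ or $M_c\ge cV_0$.

On $\{0<f\le c\}$ define $\varrho\ge r_0$ by $f=cP(\varrho)^2/P(r_0)^2$, and put $\Psi=z(\varrho)f$. There $\nabla\Psi=2\beta(\varrho)\nabla f$. Extend $\Psi$ by $z(r_0)c$ on $\{f>c\}$ and by zero on $\{f=0\}$. Apply \eqref{eq:div} to $\nabla^Mr$, with center outside the image of the support. Hessian comparison gives $\int D\dd\sigma\le0$, where
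$$
D=(\kappa+\epsilon^2)\Psi-\sqrt{1-\epsilon^2}\,|\nabla\Psi|-\epsilon|H|\Psi .
$$
Write $e_f=|\nabla f|^2/f+|H|^2f$. On $\{f\le c\}$, completing squares and using $z\le2\beta+2$ gives
$$
e_f+D\ge\bigl[\kappa z-\beta^2+\epsilon^2(z+\beta^2-z^2/4)\bigr]f\ge(\kappa z-\beta^2)f .
$$
On the same set, $-\log f\ge\kappa\varrho-\log(cL^2)-C$. By \eqref{eq:energy},
\begin{equation}\label{eq:outer}
\tau(e_f+D)-f\log f\ge\bigl(\lambda-\log(cL^2)-C\bigr)f\qquad\text{on }\{f\le c\}.
\end{equation}

On $\{f>c\}$ we have $\nabla\Psi=0$. Where $f\le(1+2\varepsilon)^2c$, we apply \eqref{eq:surplus} with $x=\Psi/f$. Elsewhere $f\le Cv^2$ and $\Psi/f\le C$. In both cases
$$
(1-\varepsilon)e_f+D\ge\bigl(\kappa^2+\tfrac12\bigr)f-Cv^2 .
$$
By \eqref{eq:flat} and Jensen's inequality, $\E(v^2)\ge2\pi emV_0^{-2/m}\int v^2$. Since $\E(v^2)\le\int_{\{f>c\}}e_f$, a small choice of $V_0$ gives
$$
\int_{\{f>c\}}(e_f+D)\ge\bigl(\kappa^2+\tfrac12\bigr)M_c+\frac\varepsilon2\,\E(v^2).
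$$
Inequality \eqref{eq:flat} also gives $\int v^2\log_+v^2\le\E(v^2)+V_0$. Using $c\ge1/\tau$ and the same two cases, we obtain
$$
\int_{\{f>c\}}f\log(f/c)\le(C+\log\tau)M_c+C\E(v^2)+C .
$$
Combine the last two estimates with \eqref{eq:outer}. Since $\alpha\kappa L+\log\tau=o(\tau)$,
$$
\W_\tau(f)\ge\lambda-\log(cL^2)+\tfrac14\tau M_c-C .
$$
In both alternatives for $c$ we have $\frac14\tau M_c-\log c\ge\log\tau-C$. Hence $\W_\tau(f)\ge\lambda+\frac13\log\tau-C$.

For the upper bound, test on $\HH^m$ with $u=AP(\max\{r,r_0\})$, normalized in $L^2$. The volume density is a constant times $e^{\kappa r}(1+O(e^{-2r}))$, so $A^2\asymp L^{-3}\asymp1/\tau$. Integrate by parts in \eqref{eq:Airy}. The boundary term, the ball $B_{r_0}$ and the error in the volume density contribute $O(\tau A^2)=O(1)$. Thus
$$
\tau\E(u^2)=\lambda-\kappa\int ru^2+O(1).
$$
The substitution $r=Lx$ gives
$$
-\int u^2\log u^2=\kappa\int ru^2-\log(A^2L^2)+O(1).
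$$
The sum is $\lambda+\frac13\log\tau+O(1)$. This proves (ii) for large $b$. For $b$ in a compact subinterval of $(0,\infty)$, part~(i) and one fixed test function give two-sided bounds, which completes (ii). Part~(iii) follows from (ii) when $b\ge1$. For $b\le1$ it follows from (i), \eqref{eq:Cheng} and the same compact-interval bound.
\end{proof}

\section{The isoperimetric inequality}\label{sec:iso}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Use the notation of Section~\ref{sec:transport}, with $k=2$. Let $R$ be the radius of $B$ and $o=(\cosh R)e$. In the half-space model of $\HH^m$, we may take $B=\{|y-o|\le\sinh R\}$. The divergence theorem for $y_m^{1-m}(y-o)$ gives
\begin{equation}\label{eq:ball}
\sinh R\,|\partial B|=\int_B\bigl(y_m+(m-1)\cosh R\bigr)\dd\sigma .
\end{equation}

Let $\rho$ equal $1/(\pi\eta)$ on the shell $\sinh^2R-\eta\le|y-o|^2\le\sinh^2R$ in $\R^{m+2}$, and zero elsewhere. Its integral over any affine two-plane is at most one. Its marginal in two horizontal directions tends to $\mathbf 1_B$ as $\eta\to0$. Apply Lemma~\ref{lem:transport} with $g=1$ and $F=c_\eta y_n^{-m}\rho$, where $c_\eta\to1$. The proof of that lemma applies unchanged at interior points.

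Since $H=0$, the quantity $\mathcal K=z\tr A-my_n$ is constant on each $P_x$. By \eqref{eq:MA} and $\det B'\le e^{\tr B'-m}$ for $B'=zA/y_n$, we have $p_x\le c_\eta\rho\,e^{\mathcal K/y_n}$. Let $\tilde\rho\ge\rho$ be the normalization of $\rho$ to a probability density on $P_x$. Its barycenter is the projection of $o$ onto $P_x$. Therefore
$$
\mathcal K+\log c_\eta\int y_np_x\ge\int y_np_x\log\frac{p_x}{\tilde\rho}\ge\int y_n(p_x-\tilde\rho)=\int e^\perp\cdot(y-o)\,p_x .
$$
The field $Y=z^{1-m}(\nabla_E\psi-o^\top)$ has length at most $z^{1-m}\sinh R$. For $y\in P_x$,
$$
z^m\operatorname{div}_EY=\mathcal K-e^\perp\cdot(y-o)+y_n+(m-1)\cosh R .
$$
Integrate against $\pi$, using cutoffs that tend to one in the interior of $\Sigma$. We obtain
$$
\sinh R\,|\partial\Sigma|\ge\int\bigl((1-\log c_\eta)y_n+(m-1)\cosh R\bigr)F\dd y .
$$
Let $\eta\to0$ and use \eqref{eq:ball}.
\end{proof}

\end{document}
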